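# An amenable vertex-transitive graph that is not quasi-isometric to any Cayley graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a locally finite, amenable, vertex-transitive graph that is not quasi-isometric to any finitely generated group. This settles the amenable case of a question of Soardi and Woess. The same construction gives an elementary amenable group, not virtually cyclic, that has a Morse element and equals its own quasi-isometry group. All its asymptotic cones have cut points, which answers a question of Olshanskii, Osin and Sapir.

## 1. Introduction

Soardi and Woess [SW] asked whether every connected, locally finite, vertex-transitive graph is quasi-isometric to a finitely generated group. The answer is yes for graphs of polynomial growth, by Trofimov [T]. In general it is no: Diestel and Leader [DL] proposed counterexamples, and Eskin, Fisher and Whyte [EFW] proved that they work. See [D] for a recent extension to horospherical products.

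In these examples the obstruction comes from non-unimodularity. Amenable vertex-transitive graphs are unimodular [SW], and to my knowledge the question has remained open for them.

**Theorem A.** *There is a connected, 11-regular, amenable (hence unimodular) vertex-transitive graph that is not quasi-isometric to any finitely generated group.*

A geodesic is *Morse* if every quasi-geodesic with endpoints on it stays within a distance of it that depends only on the quasi-geodesic constants. Answering questions of Kleiner, Olshanskii, Osin and Sapir [OOS] constructed two kinds of non-virtually cyclic groups: groups with Morse elements but no non-abelian free subgroups, and an amenable group with *one* asymptotic cone an ℝ-tree. In their problem section they ask whether *all* asymptotic cones of such an amenable group can have cut points. For a recent example of a Morse element outside acylindrical hyperbolicity, see [AZ].

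**Theorem B.** *There is a 2-generated group $G=N\rtimes\langle t\rangle$, with $N$ infinite and locally finite and $t$ of infinite order, such that:*

1. *$\langle t\rangle$ is a Morse geodesic, so every asymptotic cone of $G$ has cut points;*
2. *every self-quasi-isometry of $G$ is at bounded distance from a unique left translation, so $\mathrm{QI}(G)=G$.*

I know of no earlier infinite amenable group with property (2). Heim, MacManus and Mineh [HMM] survey the known rigid spaces. They also realise every countable group as a quasi-isometry group, using spaces assembled from rank-one symmetric spaces.

**Method.** Han and Liu [HL] show that in a proper cocompact geodesic space with three Morse boundary points, every point is a coarse centre of an ideal triangle with one fixed Morse gauge. They deduce that a quasi-isometry is determined, up to bounded distance, by its boundary map (see also [M]). We use this idea, with uniform constants, to turn any group quasi-isometric to our graph into a group of automorphisms. A Sylow argument then shows that no such group exists.

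To apply the idea we must produce Morse geodesics in an amenable graph and control the boundary maps. Our graphs are covers of lamplighter graphs, built by a lacunary limit modelled on [OOS]. Recognising long relators by their scale goes back to Bowditch [B], and Lemma 4 adapts an argument of Boler and Evans [BE]. We do not address finitely presented versions of these questions.

A *$\lambda$-quasi-isometry* or *$\lambda$-quasi-geodesic* has both constants equal to $\lambda$. Intervals consist of integers.

## 2. Lamp groups and their graphs

Fix finite groups $C\le S\le P$ in one of two ways.

* **Case A.** $P$ is the affine group of $\mathbb F_5$, $S=\{x\mapsto ax: a\neq 0\}\cong\mathbb Z/4$, and $C=\{x\mapsto\pm x\}$.
* **Case B.** $P=S=\mathbb Z/2$ and $C=1$.

In both cases $S=\langle s\rangle$ is cyclic and $|S:C|=2$. Put $\Omega=P/C$.

Take copies $P_i\ge S_i\ge C_i$ for $i\in\mathbb Z$. Let $N^0$ be the free product of the $P_i$ modulo the relations that $C_i$ commutes with $P_j$ for $i\ne j$. This group has:

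* a shift automorphism $\tau$, sending $P_i$ to $P_{i+1}$;
* for each $I\subset\mathbb Z$, a retraction $r_I$ that fixes $P_i$ for $i\in I$ and kills the other $P_i$;
* a natural surjection $\theta=(\theta_i):N^0\to\bigoplus_{\mathbb Z}P$.

A quotient $N$ of $N^0$ is *admissible* if $\tau^{\pm1}$, $\theta$ and all $r_I$ descend to it. In an admissible group put
$$U=\bigoplus_i C_i,\qquad N_I=\langle P_i:i\in I\rangle,\qquad H_I=N_IU=N_I\times\bigoplus_{j\notin I}C_j,$$
$$K_I=N_I\cap\ker\theta=H_I\cap\ker\theta .$$
For finite $I$ the group $K_I$ has finite index in $N_I$, so it is finitely generated. Applying $r_I$ shows that
$$H_I\cap H_J=U\quad\text{if } I\cap J=\emptyset. \tag{1}$$

We say that $N$ has *width $n$* if it is obtained from $N^0$ by adding relators each of which lies in some $N^0_{[h,h+n]}$. It is a *stage* of width $n$ if moreover $K_{[0,n]}$ is a finite 3-group. Thus $N^0$ is a stage of width 0.

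**Lemma 1.** *Let $N=N^0/\langle\langle\mathcal R\rangle\rangle$ be admissible.*

*(a) If $r_{I\cup J}(\mathcal R)\subset N^0_I\cup N^0_J$, then $H_{I\cup J}=H_I*_{H_{I\cap J}}H_J$.*

*(b) If $N$ has width $n$, it is the amalgam of the line of groups $B_h=H_{[h,h+n]}$, $h\in\mathbb Z$, with edge groups $H_{[h+1,h+n]}$.*

*Proof.* Since $N_F$ is a retract, it is presented by the groups $P_i$ ($i\in F$), their commutation relations, and $r_F(\mathcal R)$. In both parts, every defining relation therefore holds in one vertex group of the amalgam. This includes the commutation relations, since every edge group contains $U$. So the natural surjection from the amalgam has an inverse. ∎

**The graph $X(N)$.** Put $Y=N/U$. The vertex set is $Y\times\mathbb Z$, and the second coordinate is the *height*. Join $(y,h)$ to $(y,h+1)$, and join $(gU,h)$ to $(gxU,h)$ for $x\in P_h\setminus C_h$.

This graph is connected and has degree $|\Omega|+1$. The group $G=N\rtimes_\tau\langle t\rangle$ acts vertex-transitively, by $g(y,h)=(gy,h)$ and $t(y,h)=(\tau y,h+1)$. In Case B the graph is the Cayley graph of $G$ for $\{s_0,t\}$.

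The sets $\ell_y=\{y\}\times\mathbb Z$ are geodesics, which we call *lines*. The maps $\theta_i$ induce maps $Y\to\Omega$. Since $s_h$ centralises $U$ and $s_h^2\in U$, the map $y\mapsto ys_h$ is a well-defined involution of $Y$. It changes $\theta_h(y)$ and no other coordinate.

The group $\ker\theta$ acts freely on the vertices, and a quotient map of admissible groups induces a covering of graphs. A covering that is injective on all balls of radius $\rho$ preserves distances up to $\rho$.

**Lemma 2 (separation).** *If $y\ne y'$, any two points of $\ell_y$ within distance $d$ of $\ell_{y'}$ are at most $2d$ apart.*

*Proof.* If $(gU,h)$ is within $d$ of $\ell_{g'U}$, then $g^{-1}g'\in H_{[h-d,h+d]}$. Apply (1). ∎

If $N$ has width $n$, let $T$ be the Bass–Serre tree of Lemma 1(b), and define
$$q:X(N)\to T,\qquad q(gU,h)=gB_h.$$
This map is $G$-equivariant, 1-Lipschitz, onto on edges, and isometric on each line. By (1), the images of distinct lines overlap in length at most $n$. If $N$ is a stage, the fibres of $q$ have a common finite diameter $\delta$, so $q$ is a quasi-isometry.

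The next estimate is the source of the Morse property.

**Lemma 3.** *Let $N$ have width $n$, and let $\gamma$ be a path of length $p\geq1$ with both endpoints on a line. Every vertex of the line between these endpoints is within $2\sqrt{p(n+1)}+n+1$ of $\gamma$.*

*Proof.* We may assume that $\gamma$ runs from $(U,h_-)$ to $(U,h_+)$ with $h_-\le h_+$. The path $q\gamma$ visits each $B_h$ with $h_-\le h\le h_+$, and the first visits occur in order. Let $x_h=(g_hU,h)$ be the corresponding point of $\gamma$, where $g_h\in N_{[h,h+n]}$.

Put $\nu=n+1$ and $J=\lceil\sqrt{p/\nu}\,\rceil$, and fix $h_0\in[h_-,h_+]$. If $h_+-h_0<J\nu$, the endpoint of $\gamma$ is close enough. Otherwise there is $h=h_0+j\nu$, with $0\le j<J$, such that the subpath from $x_h$ to $x_{h+\nu}$ has length at most $p/J$.

The map $(gU,i)\mapsto(r_{[h,h+n]}(g)U,i)$ is 1-Lipschitz. It fixes $x_h$ and sends $x_{h+\nu}$ to $(U,h+\nu)$. Hence
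$$d(x_h,(U,h_0))\le p/J+J\nu\le2\sqrt{p\nu}+\nu.\qquad∎$$

## 3. From one stage to the next

Write $\Phi(K)=[K,K]K^3$, and call $K$ *residually 3* if $\bigcap_j\Phi^j(K)=1$. If $K$ is finitely generated, each $K/\Phi^j(K)$ is a finite 3-group, and the condition says that $K$ is residually a finite 3-group. Among finitely generated groups, free groups and free products of residually 3 groups are residually 3 [G]. So is a group with a residually 3 normal subgroup of 3-power index.

**Lemma 4.** *Suppose $I,J$ are finite and $H_{I\cup J}=H_I*_{H_{I\cap J}}H_J$. If $K_I$ and $K_J$ are residually 3, so is $K_{I\cup J}$.*

*Proof.* Put $Q_F=H_F/\Phi^j(K_F)$. The retraction $r=r_{I\cap J}$ shows that $Q_{I\cap J}$ embeds in $Q_I$ and in $Q_J$. So $H_{I\cup J}$ maps onto $Q=Q_I*_{Q_{I\cap J}}Q_J$.

Each nontrivial element survives in $Q$ for large $j$. This is clear for elements of the edge group. By normal forms, it remains to show that a given $u\in H_I\setminus H_{I\cap J}$ lies outside $H_{I\cap J}\Phi^j(K_I)$ for large $j$, and likewise for $J$. We may assume $u=vx$ with $v\in H_{I\cap J}$ and $x\in K_I\setminus K_{I\cap J}$. Membership would give $1\ne r(x)^{-1}x\in\Phi^j(K_I)$, which fails for large $j$.

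The image $\bar K$ of $K_{I\cup J}$ is the kernel of $\theta$ on $Q$. The homomorphism $(r_I,r_J):Q\to Q_I\times Q_J$ sends $\bar K$ into a finite 3-group. Its kernel in $\bar K$ is normal in $Q$ and meets $Q_I$ and $Q_J$ trivially, so it is free. Hence $\bar K$ is residually 3. ∎

By Lemma 1(a), Lemma 4 and induction on the length of an interval, we obtain:

$$\text{if $N$ has width $n$ and $K_{[0,n]}$ is residually 3, then $K_{\mathbb Z}$ is residually 3.}\tag{2}$$

Here we pass from finite intervals to $\mathbb Z$ using the retractions $K_{\mathbb Z}\to K_I$.

**Lemma 5.** *Let $M\geq 3$ be a power of 3, let $\mathcal E$ be a set of two-element subsets of a finite set $\Lambda$, and let $u_0\in\Lambda$. Then*
$$\langle x_u\ (u\in\Lambda)\mid x_{u_0},\ (x_ux_v^{-1})^M\ (\{u,v\}\in\mathcal E)\rangle$$
*is residually 3.*

*Proof.* By Reidemeister–Schreier, this is the even subgroup of the Coxeter group on $\Lambda$ with label $M$ on $\mathcal E$ and label $\infty$ elsewhere. That Coxeter group acts faithfully on $\mathbb R^\Lambda$ by the reflections $\sigma_u(e_v)=e_v-a_{uv}e_u$, where $a_{uu}=2$, $a_{uv}=-2\cos(\pi/M)$ on $\mathcal E$, and $a_{uv}=-4$ otherwise. (For the label $\infty$, any symmetric value at most $-2$ is allowed [BB, §4.2].)

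Since $M$ is odd, $-2\cos(\pi/M)=\zeta+\zeta^{-1}$ for a primitive $M$-th root of unity $\zeta$. So the matrices have entries in $\mathbb Z[\zeta]$. Modulo $\mathfrak p=(1-\zeta)$, whose residue field is $\mathbb F_3$, every $a_{uv}$ equals 2.

Thus, modulo $\mathfrak p$, each $\sigma_u$ fixes the hyperplane of coordinate sum zero pointwise and acts by $-1$ on the quotient. The even subgroup therefore has unipotent image modulo $\mathfrak p$. Its image modulo every $\mathfrak p^j$ is then a finite 3-group, and $\bigcap_j\mathfrak p^j=0$. ∎

**Types.** A *type* is a pair $e=(l,A)$, where $l\ge0$ and $C\subset A=A^{-1}=CAC\subset P$. Put
$$E_e=\{b\in N^0_{[0,l]}:\ r_{[1,l]}(b)=1,\ \theta_0(b)\in A\}.$$
This set is symmetric, normalised by $U$, and mapped into itself by every $r_I$. It is killed by $r_I$ if $0\notin I$. We use the same letter for its image in any admissible group. Define symmetric relations on $Y$ by
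$$gU\sim^e_h g'U\iff g^{-1}g'\in\tau^h(E_e)U.$$
The relation $\sim_h^{(0,P)}$ describes the edges at height $h$. For distinct points, $y\sim_h^{(0,S)}y'$ means $y'=ys_h$.

Let $N$ be a stage of width $n$ and $e=(l,A)$ a type with $l\le n$. Let $m>10n$, and let $M\ge3$ be a power of 3. Put $w_b=bs_mb^{-1}s_m^{-1}$ and
$$N'=N/R,\qquad R=\langle\langle\,\tau^h(w_b)^M: b\in E_e,\ h\in\mathbb Z\,\rangle\rangle. \tag{3}$$
The retraction $r_I$ kills $w_b$ unless $\{0,m\}\subset I$, in which case $r_I(w_b)=w_{r_I(b)}$. Hence $N'$ is admissible of width $m$, and $H'_I=H_I$ whenever $I$ has diameter less than $m$.

**Lemma 6.** *For every $\rho$, the group $N'$ has a quotient $N^+$ that is a stage of width $m$, with $X(N')\to X(N^+)$ injective on balls of radius $\rho$.*

*Proof.* We first show that $K'_{[0,m]}$ is residually 3.

Put $F=[0,n]\cup\{m\}$, so that $H_F=B_0*_UH_{\{m\}}$ by Lemma 1(a). The subgroup $K^\circ=K_F\cap\ker r_{[0,n]}$ has 3-power index in $K_F$, and
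$$H_F/K^\circ=N_{[0,n]}\times P\times\bigoplus_{j\notin F}C_j.$$
So $K^\circ$ acts freely on the tree of this amalgam, and the quotient is the complete bipartite graph on $\Lambda=B_0/U$ and $\Omega$.

Each nontrivial $w_b$, and each of its conjugates in $H_F$, is represented by a 4-cycle whose two vertices in $\Omega$ form a pair $\{xC,xsC\}$. These pairs partition $\Omega$. The subgraphs spanned by $\Lambda$ and one pair are therefore edge-disjoint. Killing the $M$-th powers of the 4-cycles turns $K^\circ$ into a free product of a free group and groups as in Lemma 5, one for each pair. Hence $K'_F$ is residually 3.

Now apply Lemmas 1(a) and 4 in $N'$ twice. Apply them first to $F$ and $[m-n,m]$, and then to $F\cup[m-n,m]$ and $[0,m-1]$. The groups $K'_{[m-n,m]}=K_{[m-n,m]}$ and $K'_{[0,m-1]}=K_{[0,m-1]}$ are residually 3 by (2). So $K'_{[0,m]}$ is residually 3, and by (2) so is $K'_{\mathbb Z}$.

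Let $N^+$ be the quotient of $N'$ by the normal closure of all shifts of $\Phi^j(K'_{[0,m]})$. Each $r_I$ maps $\Phi^j(K'_{[0,m]})$ into itself, so $N^+$ is a stage of width $m$. The kernel of $N'\to N^+$ lies in $\Phi^j(K'_{\mathbb Z})$.

Only finitely many elements of $K'_{\mathbb Z}$ move a given vertex by at most $2\rho$. For large $j$ the kernel contains none of them except 1. Transitivity gives the same conclusion at every vertex. ∎

## 4. Zigzags and the construction

Keep the notation of (3). For $b\in E_e$ with $b\notin U$ in $N$, consider the $w_b$-periodic sequence
$$\dots,\ U,\ bU,\ bs_mU,\ bs_mb^{-1}U,\ w_bU,\ \dots$$
in $Y$. Its translates $(y_j)_{j\in\mathbb Z}$ by elements $gt^h$, $g\in N$, are the *zigzags of level $h$*. Consecutive terms are distinct, and they form alternately

* a *low turn*, where $y_j\sim_h^ey_{j+1}$, and
* a *high turn*, where $y_{j+1}=y_js_{h+m}$.

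Every pair of distinct points with $y\sim_h^ey'$ is a low turn of some zigzag of level $h$.

The *zigzag path* $\mathbb Z\to X(N)$ runs at unit speed through the *sides* $\{y_j\}\times[h,h+m]$, alternately up and down. At each turn it jumps to the next side within a fibre of $q$, so by at most $\delta$. We allow translations and reflections of the parameter.

The image of this path in $T$ backtracks by at most $n$ at each turn. Removing the backtracking leaves a geodesic, the *axis* of the zigzag. The corresponding conjugate of $w_b^M$ translates the axis by $4M$ maximal height-monotone arcs. Its translation length depends only on the axis, and lies between $3.2mM$ and $4mM$.

The group $R$ meets each $B_h$ trivially, so it acts freely on $T$. Put $\Delta=R\backslash T$. One period of an axis projects to a closed path in $\Delta$, called a *relator cycle*. These cycles normally generate $\pi_1(\Delta)=R$. The induced map $q':X(N')\to\Delta$ is a quasi-isometry with constants depending only on $\delta$.

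**Lemma 7.** *There is $\beta$, independent of $M$, such that the following hold for large $M$.*

*(a) Every nontrivial closed reduced path in $\Delta$ has a subpath consisting of all but at most $\beta$ edges of a relator cycle.*

*(b) $\Delta$ has girth at least $3mM$, and relator cycles are 2-bi-Lipschitz embedded. In particular, $X(N)\to X(N')$ is injective on balls of radius $mM$.*

*Proof.* There are finitely many $G$-orbits of axes. The element $w_b$ acts cocompactly on its axis. The stabiliser of a vertex of this axis contains $\bigoplus_{j\notin[0,m]}C_j$ with finite index, and this subgroup centralises $w_b$. It follows that only finitely many axes pass through each vertex.

Distinct axes cannot share a ray. Otherwise, translating one along the other would give infinitely many axes through one vertex. Since $G$ is vertex-transitive on $T$, the overlaps of distinct axes are bounded by some $\beta_0$, independent of $M$.

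Regard the relator cycles, with their cyclic shifts and inverses, as words in the free group on the edges of $\Delta$. A common prefix of two distinct words lifts to an overlap of distinct axes. So these words satisfy $C'(\mu)$ with $\mu=(\beta_0+1)/(3mM)$.

Greendlinger's lemma [LS, Theorem V.4.4] states that if $\mu\le1/6$, every nontrivial reduced consequence of the relators contains a subword of a relator $r$ of length greater than $(1-3\mu)|r|$. This gives (a) with $\beta=4(\beta_0+1)$, and hence the girth bound.

Finally, two points of a relator cycle are joined by an arc of it of length at most $2mM$. Any different reduced path between them has length at least $mM$. This gives the bi-Lipschitz bound. ∎

**Lemma 8 (recognition).** *Given the stage $N$ and $\lambda\geq1$, there is $\kappa$ with the following property. For all $e,m$ as above and all sufficiently large $M$, there is $\rho$ such that the following holds.*

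*Let $X(N')\to X$ be a covering that is injective on balls of radius $\rho$, and let $\varphi$ be a $\lambda$-quasi-isometry of $X$. For every zigzag path $c$, projected to $X$, there are a projected zigzag path $c'$ and a $\kappa$-quasi-isometry $\psi:\mathbb Z\to\mathbb Z$ with*
$$d\big(\varphi c(u),\,c'\psi(u)\big)\le\kappa\quad\text{for all }u.$$

*Proof.* Call a constant *controlled* if it depends only on $N$ and $\lambda$.

By Lemma 7(b), a zigzag path defines a controlled quasi-isometric embedding of the cycle $\mathbb Z/4mM$ into $X(N')$. If $\rho$ is large, the same holds for $c$ and $\varphi c$ in $X$, and the image of $\varphi c$ lifts isometrically to $X(N')$. Composing this lift with $q'$ gives a controlled quasi-isometric embedding $f:\mathbb Z/4mM\to\Delta$.

Join consecutive values of $f$ by geodesics and lift to $\tilde f:\mathbb Z\to T$. Then $\tilde f(u+4mM)=g\tilde f(u)$ for some $g\in R$. By the girth bound, $\tilde f$ is a controlled quasi-geodesic on all intervals of a length that tends to infinity with $M$. In a tree, a local quasi-geodesic at a sufficiently large scale is a global one, with constants depending only on the local constants [CDP, Ch. 3].

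So $\tilde f$ follows a $g$-invariant geodesic $L$ at controlled distance. The closed reduced path $\langle g\rangle\backslash L\to\Delta$ is again a controlled quasi-isometric embedding of a cycle.

By Lemma 7(a), this cycle has a subpath $\sigma$ consisting of all but at most $\beta$ edges of a relator cycle. The endpoints of $\sigma$ are at most $\beta$ apart in $\Delta$, while the length of $\sigma$ tends to infinity with $M$. So the rest of our cycle has length bounded independently of $M$. By the girth bound it equals the rest of the relator cycle.

Thus $L$ is the axis of a zigzag. Let $c'$ be its path. Both $\tilde f$ and the image of that path in $T$ follow $L$ with controlled constants, which defines $\psi$. Project to $\Delta$, pass to $X(N')$ through $q'$, and project to $X$. This gives the estimate. ∎

It matters that $\kappa$ does not depend on $m$.

**The construction.** Choose types $e_k=(l_k,A_k)$, $k\ge0$, with $l_k\le k$, so that every type occurs infinitely often. Start from $N^0$, with $n_0=0$. Given a stage $N^k$ of width $n_k\ge k$ and fibre diameter $\delta_k$, make the following choices in order.

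1. Choose an integer $\kappa_k>k+n_k+\delta_k$ as in Lemma 8 for $\lambda=k+1$. Put $a_k=2^{\kappa_k}$.
2. Choose a prime $m_k>a_k^3$.
3. Choose a large power $M_k$ of 3, and form $(N^k)'$ using $e_k,m_k,M_k$.
4. Use Lemma 6 to choose a stage $N^{k+1}$ of width $n_{k+1}=m_k$.

By Lemmas 7 and 6, each of the two new coverings can be made injective on balls as large as we wish. We require radius at least $\rho_k=(m_k+1)^2$, and at least every radius required earlier. In step 4 we also require the radius $\rho$ of Lemma 8.

From now on $N$ is the direct limit, $G=N\rtimes\langle t\rangle$, $Y=N/U$ and $X=X(N)$. They have the following properties.

* $N$ is admissible, and $K_I$ is a finite 3-group for every finite $I$. So $N$ is locally finite.
* $X(N^k)\to X$ is injective on balls of radius $\rho_k$.
* Lemma 8 applies in $X$ to the projected zigzags of step $k$, which we call *$k$-zigzags*. Their consecutive terms remain distinct, because $\delta_k<\rho_k$.

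## 5. Morse lines and centres

**Lemma 9.** *The lines of $X$ are uniformly Morse. Moreover, for every $\lambda$ there is $D$ with the following property. If a $\lambda$-quasi-geodesic has endpoints within $d$ of a line, then all its points at parameter distance at least $D(d+1)$ from both ends lie within $D$ of that line.*

*Proof.* Consider a path of length $p\ge1$ with endpoints on a line. Take the least $k$ with $p\le\rho_k$, so that $n_k+1\le\sqrt p$. The path and the line segment between its endpoints lift to paths with common endpoints in $X(N^k)$. By Lemma 3,
$$\text{every vertex of the segment is within $3p^{3/4}$ of the path.}\tag{4}$$

The usual proof of the Morse lemma now applies. Replace a $\lambda$-quasi-geodesic with endpoints on a line by a nearby edge path $\gamma$ whose subpaths have length linearly bounded by the distance between their endpoints. Let $x$ be a vertex of the segment farthest from $\gamma$, at distance $d_0$.

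Move $2d_0$ along the segment in each direction from $x$, stopping at an endpoint if necessary. Join these two points to $\gamma$ by shortest paths, and follow $\gamma$ in between. The resulting path has length $O_\lambda(d_0+1)$ and avoids the open $d_0$-ball about $x$. By (4), $d_0$ is bounded in terms of $\lambda$.

The points of $\gamma$ nearest to consecutive vertices of the segment now bound subpaths of bounded length, and these subpaths cover $\gamma$. So $\gamma$ stays near the segment.

For the last statement, take a point of the line within $d$ of the initial endpoint. Join it to a nearest point of the quasi-geodesic, and discard the part before that point. The triangle inequality shows that the result is a quasi-geodesic with constants depending only on $\lambda$. Do the same at the other end. We have discarded pieces of length $O_\lambda(d+1)$, and the Morse property applies to what remains. ∎

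Every vertex $(y,h)$ is a centre of the ideal triangle formed by the two ends of $\ell_y$ and the upper end of $\ell_{ys_h}$. The centre argument of Han and Liu therefore takes the following explicit form.

**Lemma 10 (centres).** *If a $\lambda$-quasi-isometry $\varphi$ of $X$ sends every line into a bounded neighbourhood of itself, then it moves every vertex by at most $5D+4\lambda$.*

*Proof.* By Lemma 9, $\varphi$ sends every line into its $D$-neighbourhood. The vertex $x=(y,h)$ lies on $\ell_y$ and is adjacent to $\ell_{ys_h}$. So $\varphi(x)$ is within $D$ of a point $x'\in\ell_y$, and $x'$ is within $2D+2\lambda$ of $\ell_{ys_h}$. Lemma 2 gives $d(x,x')\le4D+4\lambda$. ∎

## 6. The quasi-isometries of $X$

Let $\mathcal A$ be the group of pairs $(\alpha,z)$, with $\alpha$ a permutation of $Y$ and $z\in\mathbb Z$, such that
$$y\sim^e_hy'\iff\alpha y\sim^e_{h+z}\alpha y'\qquad\text{for all }e,h,y,y'.$$
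It acts on $X$ by the graph automorphisms $(y,h)\mapsto(\alpha y,h+z)$. The action of $G$ factors through $\mathcal A$.

**Theorem 11.** *Every $\lambda$-quasi-isometry $\varphi$ of $X$ is at bounded distance from a unique element of $\mathcal A$. The bound depends only on $\lambda$.*

*Proof.* We work with large $k$ and write $\kappa,a,m$ for $\kappa_k,a_k,m_k$. Call a quantity *small* if it is bounded by a fixed polynomial in $\kappa$. Since $a=2^\kappa$, small quantities are negligible compared with every positive power of $a$. Recall that $m>a^3$.

**Step 1: $\varphi$ permutes the lines.** Fix $y\in Y$ and a large $k$ with $e_k=(0,S)$. Choose $k$-zigzag paths $c_1,c_2$ of levels $-a$ and $a-m$, each with a side on $\ell_y$. Parametrise them so that $c_1(u)=c_2(u)=(y,u)$ for $|u|<a$. Let $c_i',\psi_i$ be given by Lemma 8, normalised so that $\psi_i(0)=0$.

We claim that $c_1'$ has no turn at a parameter in $[-\sqrt a,\sqrt a]$. Suppose it has one, between distinct lines $\ell'$ and $\ell''$. Consider the two arms of length $a^{2/3}$ at this turn. They lie within a small distance of $\varphi(\{y\}\times(-a,a))$. Hence they lie within a small distance of a piece of $c_2'$ of length less than $m$, which meets at most two sides.

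By Lemma 2, there are exactly two such sides, and they lie on $\ell'$ and $\ell''$. By the same lemma, the turn between them is at a small distance from the turn of $c_1'$. The far end of the arm on $\ell'$ is not close to $\ell''$, so it is close to the side of $c_2'$ on $\ell'$. Thus the sides of $c_1'$ and $c_2'$ on $\ell'$ leave their turns in the same direction. Both contain a point $x$ at distance $a^2$ from the turn of $c_1'$.

The point $x$ is at a small distance from some $\varphi c_1(u)$ with $10a\le|u|\le m/2$. It is also at a small distance from some $\varphi c_2(v)$. So $d(c_1(u),c_2(v))$ is small. But $c_1(u)$ has height at least $8a$, while $c_2(v)$ has height at most $a$. This contradiction proves the claim.

It follows that $\varphi(\{y\}\times[-a^{1/3},a^{1/3}])$ lies within $\kappa$ of a single line. By Lemma 9, $\varphi(\{y\}\times[-a^{1/4},a^{1/4}])$ lies within $D$ of that line. By Lemma 2 the line is the same for all large $k$ of this type. Call it $\ell_{\alpha y}$.

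Then $\varphi(\ell_y)$ lies within $D$ of $\ell_{\alpha y}$. Applying the same argument to a quasi-inverse shows that $\alpha$ is a permutation of $Y$. The induced quasi-isometry $\ell_y\to\ell_{\alpha y}$ either preserves or reverses the upward direction. Write $\varepsilon(y)=\pm1$ accordingly.

**Step 2: for large $k$, $\alpha$ maps $k$-zigzags to $k$-zigzags.** Let $c$ be the path of a $k$-zigzag $(y_j)$, and take $c',\psi$ from Lemma 8. The $j$-th side of $c$ corresponds under $\psi$ to a piece of $c'$ of length at least $m/\kappa-\kappa$. This piece lies within a small distance of $\ell_{\alpha y_j}$.

Consecutive sides of $c'$ lie on distinct lines. So by Lemma 2 this piece is contained, up to a small error, in one side of $c'$, and that side lies on $\ell_{\alpha y_j}$. Since $\alpha y_j\ne\alpha y_{j+1}$ and $\psi$ is coarsely monotone, successive sides of $c$ correspond to successive sides of $c'$. Hence $(\alpha y_j)$ is the zigzag of $c'$.

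Sides alternate in direction, so $\varepsilon$ is constant along the zigzag. If it equals $+1$, high turns go to high turns and low turns to low turns. If it equals $-1$, they are exchanged.

**Step 3: $\alpha$ comes from $\mathcal A$.** Low turns of type $(0,P)$ connect all of $Y$, so $\varepsilon$ is constant.

Suppose $\varepsilon=-1$. The cosets $U$, $s_0U$ and $s_1s_0s_1^{-1}U$ are pairwise related by $\sim_0^{(1,P)}$. They are distinct in $N^0/U$ by Lemma 1, and they remain distinct in $Y$ because $\rho_0\ge7$. Any two of their images would form a high turn. This is impossible: if $ys_i\ne ys_j$, these two points differ in two $\theta$-coordinates. Hence $\varepsilon=+1$.

Every pair $\{y,ys_h\}$ is a high turn of a $k$-zigzag whenever $e_k=(0,S)$. So there is a unique integer $\eta_y(h)$ with
$$\alpha(ys_h)=\alpha(y)s_{\eta_y(h)}.$$
Take a $k$-zigzag of this type through $y$, of level $h$, and let its image have level $h'$. The two turns at $y$ give
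$$\eta_y(h)=h',\qquad \eta_y(h+m_k)=h'+m_k.$$
So $\eta_y(h)-h$ has period $m_k$ for infinitely many distinct primes $m_k$. It is therefore a constant $z(y)$.

Now take a $k$-zigzag $(y_j)$ of any type, with $k$ large. If it has level $h$ and its image has level $h'$, the high turns give $h'=h+z(y_j)$ for every $j$. Hence $z$ is constant on $Y$. The low turns then show that $y\sim_h^ey'$ implies $\alpha y\sim^e_{h+z}\alpha y'$, for every type $e$. The same argument for a quasi-inverse, whose constant must be $-z$, gives the converse. Thus $\Psi=(\alpha,z)\in\mathcal A$.

**Step 4: conclusion.** Lemma 10 applies to $\Psi^{-1}\varphi$ and gives the uniform bound. For uniqueness, an element of $\mathcal A$ at bounded distance from the identity has $\alpha=\mathrm{id}$ by Lemma 2. It then has $z=0$, because $y\sim_j^{(0,S)}ys_h$ only for $j=h$. ∎

## 7. Proofs of the theorems

**Proof of Theorem B.** Take Case B, so that $X$ is the Cayley graph of $G=\langle s_0,t\rangle$. The group $N$ is locally finite and maps onto $\bigoplus_{\mathbb Z}\mathbb Z/2$. So $G$ is elementary amenable and not virtually cyclic.

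The line $\langle t\rangle$ is Morse by Lemma 9. In any asymptotic cone, every point of the limit of a Morse geodesic separates its two halves [DMS, Proposition 3.24]. This proves (1).

Let $(\alpha,z)\in\mathcal A$. After composing with an element of $G$, we may assume $z=0$ and $\alpha(1)=1$. Then $\alpha(ys_h)=\alpha(y)s_h$ for all $y,h$, so $\alpha=\mathrm{id}$. Hence $\mathcal A=G$, and (2) follows from Theorem 11. ∎

For the rest of the paper take Case A. Then $\Omega$ is the set of the ten two-element subsets of $\mathbb F_5$.

**Lemma 12.** *If $(\alpha,0)\in\mathcal A$, there are unique $\sigma_i\in P$ such that $\theta_i(\alpha y)=\sigma_i\theta_i(y)$ for all $y$ and $i$.*

*Proof.* Points related by some $\sim_h^{(l,C)}$ have the same $\theta$-coordinates. Conversely, points with the same coordinates have the form $gU$ and $gxU$, where $x\in\ker\theta$ comes from some $N^0_{[i,j]}$. Write
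$$x=\prod_{h=i}^{j}r_{[h,j]}(x)\,r_{[h+1,j]}(x)^{-1}.$$
The factor indexed by $h$ lies in $\tau^h(E_{(j-h,C)})$. So these relations generate the equivalence relation of having the same coordinates. Hence $\alpha$ induces a permutation of the set of finitely supported configurations in $\Omega^{\mathbb Z}$.

By type $(0,P)$, this permutation preserves the relation of differing exactly in coordinate $h$. So the $i$-th coordinate of the image depends only on the $i$-th coordinate, through a permutation $\sigma_i$ of $\Omega$. By the types $(0,A)$, $\sigma_i$ preserves every $P$-orbit of unordered pairs in $\Omega$.

In particular $\sigma_i$ preserves disjointness, so it lies in the automorphism group $\mathrm{Sym}(\mathbb F_5)$ of the Petersen graph. It also preserves the relation of having the same midpoint. The transposition $(0\,1)$ does not preserve that relation, and $P$ is a maximal subgroup of $\mathrm{Sym}(\mathbb F_5)$. Hence $\sigma_i\in P$. ∎

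**Proof of Theorem A.** The graph $X$ is connected, vertex-transitive and 11-regular. Put $Y_r=H_{[1,r]}/U$. This finite set maps onto $\Omega^r$, and every fibre has odd cardinality $|K_{[1,r]}|$. The set $Y_r\times[1,r]$ has $r|Y_r|$ vertices and $2|Y_r|$ boundary edges. So $X$ is amenable.

Suppose $f:\Gamma\to X$ is a quasi-isometry from a finitely generated group. Conjugating left translations by $f$ gives quasi-isometries of $X$ with uniform constants. Theorem 11 turns them into a homomorphism $\Gamma\to\mathcal A$ whose orbit map is at bounded distance from $f$. So there is an integer $\nu$ such that $\Gamma$ has at most $\nu$ vertex orbits and all vertex stabilisers have order at most $\nu$.

Let $\Gamma_r$ be the subgroup of $\Gamma$ that preserves heights and the set $Y_r$. The set $Y_r$ is a class of the equivalence relation generated by $\sim_h^{(0,P)}$, $1\le h\le r$. So any element of $\Gamma$ taking one point of $Y_r\times\{0\}$ to another lies in $\Gamma_r$. Hence $\Gamma_r$ has at most $\nu$ orbits on $Y_r$, with stabilisers of order at most $\nu$.

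Counting orbits gives $\nu!\,|Y_r|=j\,|\Gamma_r|$ for an integer $j$ with $1\le j\le\nu\cdot\nu!$. Since $2^r$ divides $|Y_r|$, a Sylow 2-subgroup $Q$ of $\Gamma_r$ satisfies
$$|Q|\ge\frac{2^r}{\nu\cdot\nu!}.\tag{5}$$

Lemma 12 gives a homomorphism $\sigma:Q\to P^r$. Its image lies in a product of Sylow 2-subgroups of $P$, each cyclic of order 4. So $g\mapsto\sigma(g)^2$ is a homomorphism. Let $Q_0$ be its kernel. Every square in $Q$ lies in $Q_0$, so the image of this homomorphism lies in $\sigma(Q_0)$. Therefore $|Q|\le|Q_0|^2$.

In each coordinate, $\sigma(Q_0)$ lies in a conjugate of $C$, which fixes a point of $\Omega$. So $Q_0$ fixes a point of $\Omega^r$ and acts on the fibre above it. This fibre has odd cardinality and $Q_0$ is a 2-group, so $Q_0$ fixes a point of $Y_r$. Thus $|Q_0|\le\nu$ and $|Q|\le\nu^2$. For large $r$ this contradicts (5). ∎
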